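\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\uu}{\mathfrak u}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

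\begin{document}

\title{\bf\Large Dimension-Free Weighted Norm Inequalities and Gehring's Lemma
via the Heat Semigroup and Random Grids
\footnotetext{2020 {\it Mathematics Subject Classification}.
Primary 42B20; Secondary 42B25, 42B35, 35K08, 60G46.
\endgraf {\it Key words and phrases.} Muckenhoupt weight, Riesz transform,
maximal operator, Gehring's lemma, Calder\'on--Zygmund decomposition,
dimension-free estimate.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-1.2cm}

\begin{center}
\begin{minipage}{13cm}
{\small {\bf Abstract}\quad
Let $p\in(1,\infty)$ and let $w$ be a Muckenhoupt $A_p$ weight on $\R^n$,
with its classical characteristic taken over either cubes or Euclidean balls.
This article proves that the vector of Riesz transforms and the centered
Hardy--Littlewood maximal operator over Euclidean balls are bounded on
$L^p(w)$ with constants that depend only on $p$ and this characteristic,
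and not on $n$. For cubes, we also prove that Gehring's lemma, the reverse
H\"older inequality, and the openness of the $A_p$ condition hold with
exponents and constants independent of $n$. These results rest on a
Calder\'on--Zygmund decomposition into cubes in which the factor $2^n$ is
replaced by a dimension-free constant, at the cost of an arbitrarily small
error in $L^p$. The cubes come from nested grids whose subdivision numbers
are random products of primes.}
\end{minipage}
\end{center}

\tableofcontents

\section{Introduction}

Let $p\in(1,\infty)$ and $p':=p/(p-1)$. A \emph{weight} is a locally
integrable function on $\R^n$ that is positive almost everywhere.
Its \emph{Muckenhoupt characteristic} is
$$
[w]_p^{\rm cube}:=\sup_Q w_Q\left[(w^{1-p'})_Q\right]^{p-1},
\qquad\text{where } f_Q:=\frac1{|Q|}\int_Q f(x)\,dx
$$
and $Q$ runs over the cubes with edges parallel to the axes. Using Euclidean
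balls instead, one obtains $[w]_p^{\rm ball}$. For fixed $n$ the two
quantities are comparable, and $w\in A_p$ means that they are finite. Let
$$
\cM f(x):=\sup_{r\in(0,\infty)}|f|_{B(x,r)}
\quad\text{and}\quad
\cR f:=(R_1f,\ldots,R_nf)=\nabla(-\Delta)^{-1/2}f
$$
be the centered maximal function over Euclidean balls and the vector of Riesz
transforms. The following two theorems are classical. The first is due to
Muckenhoupt, to Hunt, Muckenhoupt, and Wheeden, and to Coifman and Fefferman.
The second is due to Stein.

\begin{letterthm}[\cite{mu,hmw,cf}]\label{thA}
If $[w]_p^{\rm cube}\le D$ or $[w]_p^{\rm ball}\le D$, then, for any
$f\in L^p(w)$,
\begin{equation}\label{main}
\|\cM f\|_{L^p(w)}
+\bigg\|\bigg(\sum_{j=1}^n|R_jf|^2\bigg)^{1/2}\bigg\|_{L^p(w)}
\le C\|f\|_{L^p(w)},
\end{equation}
where $C$ depends only on $n$, $p$, and $D$.
\end{letterthm}

\begin{letterthm}[\cite{st,sts}]\label{thB}
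If $w\equiv1$, then \eqref{main} holds with $C$ depending only on $p$.
\end{letterthm}

Our starting point is the article of Dai, Saksman, Yang, Yuan, and Zhang
\cite{dsyyz}, in which distance formulas of Garnett--Jones type are
transferred from differences to heat semigroups by means of ball averages.
The model for these formulas is the theorem of Garnett and Jones \cite{gj}:
the distance from $f\in\mathrm{BMO}$ to $L^\infty$ is comparable to the
infimum of those $\delta>0$ for which $e^{f/\delta}\in A_2$. Through
Theorem~\ref{thA}, it leads to a Helson--Szeg\H o theorem for the Riesz
transforms. The constants in this circle of results, including those in the
passage from averages to semigroups, are allowed to depend on $n$.
Here we ask whether the underlying weighted theory depends on $n$ at all,
that is, whether Theorems \ref{thA} and \ref{thB} have a common
generalization.

The dimension-free weighted results that we know from the literature all
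change the hypothesis on the weight.
\begin{itemize}
\item One may replace the averages in the characteristic by heat or Poisson
extensions, as Petermichl and Volberg \cite{pv} did with the heat kernel.
Domelevo, Petermichl, and Wittwer \cite{dpw} bounded $\cR$ on $L^2(w)$ by an
absolute multiple of the Poisson characteristic, which defines a strictly
smaller class when $n>1$. Slavin and Zatitskii \cite{sz} transferred all
one-dimensional integral estimates to the heat and Poisson classes.
\item One may take the supremum over all rectangles. Then a rising sun lemma
is available \cite{kls}, and the reverse H\"older and Gehring inequalities are
dimension-free \cite{lpr,br}. A dimension-free Calder\'on--Zygmund
decomposition also holds for Wik's ``false cubes'' \cite{wik,bdg}.
\item One may restrict attention to special weights, such as powers of $|x|$;
see \cite{dv}.
\end{itemize}
For cubes, the factor $2^n$ in the Calder\'on--Zygmund decomposition enters
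the standard proofs. For instance, the reverse H\"older exponent of Hyt\"onen,
P\'erez, and Rela \cite{hpr} is $1+1/(2^{n+1}[w]_{A_\infty}-1)$.
This obstacle is discussed in \cite{css,pr}.

We prove that Theorem \ref{thA}, with its hypothesis unchanged, holds with a
constant independent of $n$. We prove the same for Gehring's lemma \cite{ge}
on cubes.

Section \ref{s2} states these results. Section \ref{s3} formulates two general
theorems behind them, and Section \ref{s4} gathers standard tools. The first
general theorem is reduced in Section \ref{s5} to three propositions, which
are proved in Section \ref{s6}. The second is reduced in Section \ref{s7} to an
arithmetic proposition, which is proved in Section \ref{s8}. Section \ref{s9}
applies both theorems to cubes and balls.

Our conventions are as follows. Let $\N:=\{1,2,\ldots\}$ and
$\Z_+:=\N\cup\{0\}$. Cubes are half-open. Vectors and matrices carry the
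Euclidean and the Hilbert--Schmidt norms. The positive constants $C$ and $c$,
and those implicit in $\lesssim$, \emph{never depend on $n$} from now on.
We write $H_t:=e^{t\Delta}$ and normalize the symbols of convolution operators
so that $H_t$ has symbol $e^{-t|\xi|^2}$. Finally,
$\omega(s):=\min\{s,1/s\}$ for $s\in(0,\infty)$.

\section{Summary of main results}\label{s2}

\begin{theorem}\label{t-main}
Let $p\in(1,\infty)$ and $D\in[1,\infty)$. There exists a constant $C$,
depending only on $p$ and $D$, such that \eqref{main} holds for any $n\in\N$,
any weight $w$ on $\R^n$ with
$$\min\left\{[w]_p^{\rm cube},[w]_p^{\rm ball}\right\}\le D,$$
and any $f\in L^p(w)$.
\end{theorem}

For $s\in(0,1]$, the operator $e^{-t(-\Delta)^s}$ is a mixture of ball
averages. Thus the maximal operators of these semigroups obey the same bound.

For cubes, the main step is the following form of Gehring's lemma.

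\begin{theorem}\label{t-geh}
Let $p\in(1,\infty)$ and $D\in[1,\infty)$. There exists $\eta\in(0,1]$,
depending only on $p$ and $D$, with the following property. If $n\in\N$,
$Q_0\subset\R^n$ is a cube, and a nonnegative $f\in L^p(Q_0)$ satisfies
$(f^p)_Q\le D(f_Q)^p$ for any cube $Q\subset Q_0$, then
$$(f^{p+\eta})_{Q_0}\le 2D\,(f_{Q_0})^{p+\eta}.$$
\end{theorem}

\begin{corollary}\label{c-rh}
Let $p\in(1,\infty)$ and $D\in[1,\infty)$. There exist $\eta>0$,
$\widetilde p\in(1,p)$, and $C$, depending only on $p$ and $D$, such that
$[w]_p^{\rm cube}\le D$ implies
$$
(w^{1+\eta})_Q\le C(w_Q)^{1+\eta}\ \text{ for any cube }Q,\qquad
[w^{1+\eta}]_p^{\rm cube}\le C,\qquad [w]_{\widetilde p}^{\rm cube}\le C.
$$
\end{corollary}

Theorem \ref{t-geh} follows from a new Calder\'on--Zygmund decomposition.

\begin{theorem}\label{t-cz}
Let $p\in(1,\infty)$ and $\varepsilon\in(0,1)$. There exists a constant $A$,
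depending only on $p$ and $\varepsilon$, with the following property. Let
$n\in\N$, let $Q_0\subset\R^n$ be a cube, let $f\in L^p(Q_0)$ be nonnegative,
and let $\lambda>0$ satisfy $\lambda\ge f_{Q_0}$. Then there exist disjoint
cubes $Q_1,Q_2,\ldots\subset Q_0$ such that $f_{Q_i}>\lambda$ for any $i\ge1$,
$f\le\lambda$ almost everywhere outside their union, and
\begin{equation}\label{cz}
\sum_{\{i\ge1:\ f_{Q_i}>A\lambda\}}|Q_i|\,(f_{Q_i})^p
\le\varepsilon\int_{Q_0}(f-\lambda)_+^p\,dx.
\end{equation}
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] The exceptional cubes in \eqref{cz} cannot be avoided, and the
theorem fails for $p=1$. To see this, let $Q_0:=[0,1)^n$ and $\lambda:=2$, and
let $f$ spread mass $1/2$ uniformly over each of two opposite corner cubes of
very small edge length $\rho$. A cube with average larger than $2$ meets only
one of them, and two disjoint subcubes of $Q_0$ cannot both have edge length
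larger than $1/2$. Hence, at one of the two corners, the selected cubes with
average at most $A\lambda$ carry mass at most $2A(1/2+\rho)^n$.
\item[(ii)] We do not optimize the dependence on $D$, and we do not claim a
dimension-free bound that is linear in the $A_2$ characteristic. Nor do we
treat the maximal operator over cubes, for which the unweighted dimension-free
bound is due to Bourgain \cite{bo2}.
\end{itemize}
\end{remark}

Several of our methods are known. The comparison of averages with a semigroup
through their symbols comes from \cite{bo1,ca}, and the summation of
Littlewood--Paley pieces by interpolation with change of measure comes from
\cite{dr}. We also use Rota's dilation \cite{ro}, a stopping time argument of
Lacey \cite{la}, and Gross's method for hypercontractivity \cite{gr}. Random
translations of the dyadic grid are a standard device; see \cite{gj2}. They are
not available inside a fixed cube, and we randomize the subdivision numbers
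instead.

\section{Framework and general results}\label{s3}

For a measure $\mu$ on $\R^n$ and $r\in(0,\infty)$, let $\mu_r$ be its image
under $x\mapsto rx$. Let $\gamma$ be the standard Gaussian measure and let
$\uu$ be the uniform probability measure on $[-1/2,1/2]^n$. The letter $\nu$
denotes one of the two product measures
$$\nu=\gamma\qquad\text{or}\qquad\nu=\uu*\uu*\uu.$$
For a real-valued function $b$ and $q\in[1,\infty]$, let
$$
\|f\|_{p,b}:=\|e^bf\|_{L^p}\quad\text{and}\quad
\|\{f_i\}\|_{p,b,q}:=\big\|\,\|\{f_i\}\|_{\ell^q}\big\|_{p,b}.
$$

\begin{definition}
Let $p\in(1,\infty)$ and let $b:\R^n\to\R$ be measurable. The pair $(p,b)$ is
\emph{admissible} if there exist $\alpha>p$, $\beta>p'$, and $D\ge1$ such
that, for any $r\in(0,\infty)$,
\begin{equation}\label{adm}
(\nu_r*e^{\alpha b})^{1/\alpha}\,(\nu_r*e^{-\beta b})^{1/\beta}\le D
\quad\text{on }\R^n.
\end{equation}
We call $p,\alpha,\beta$, and $D$ the \emph{data} of the pair.
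\end{definition}

\begin{remark}\label{r-open}
If $(p,b)$ is admissible, then so is $(p',-b)$. Moreover, $(\widetilde p,sb)$
is admissible, with data $\widetilde p,\alpha/s,\beta/s,D^s$, whenever
$(\widetilde p,s)$ lies in a neighborhood of $(p,1)$ determined by the data.
By Jensen's inequality, \eqref{adm} implies
\begin{equation}\label{adm2}
\nu_r*e^{\alpha b}\le D^\alpha e^{\alpha\,\nu_r*b}
\quad\text{and}\quad
\nu_r*e^{-\beta b}\le D^\beta e^{-\beta\,\nu_r*b}.
\end{equation}
\end{remark}

\begin{theorem}\label{t-gen}
Let $(p,b)$ be admissible. There exist $n_0$ and $C$, depending only on the
data, such that, if $n\ge n_0$, then
$\|\cM f\|_{p,b}+\|\cR f\|_{p,b}\le C\|f\|_{p,b}$ whenever the right-hand side
is finite.
\end{theorem}

The second general result concerns the cube $Q_0:=[0,1)^n$. For $m\in\N$, let
$\cD(m)$ be its partition into $m^n$ cubes of edge length $1/m$, and let
$\Pi_mf:=\sum_{Q\in\cD(m)}f_Q\one_Q$. A \emph{chain} is a sequence of integers
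$1=m_0<m_1<\cdots$, each of which divides the next. The partitions $\cD(m_k)$
are then nested, and we let
$$d_kf:=\Pi_{m_{k+1}}f-\Pi_{m_k}f,\qquad k\in\Z_+.$$
A sequence of sets $\{G_k\}_{k\in\Z_+}$ is \emph{$\delta$-thin} for the chain
if each $G_k$ is a union of cubes of $\cD(m_{k+1})$ and
$|G_k\cap Q|\le\delta|Q|$ for any $Q\in\cD(m_k)$. For the dyadic chain, such
sets are empty when $\delta<2^{-n}$. The next theorem is a dimension-free
substitute for this fact.

\begin{theorem}\label{t-grid}
For any $\varepsilon\in(0,1)$, there exist $\delta\in(0,1)$ and a random
chain, both independent of $n$, such that
$$
\EE\sum_{k\in\Z_+}\int_{G_k}|d_kf|^2\,dx\le\varepsilon\|f\|_{L^2(Q_0)}^2
$$
for any $f\in L^2(Q_0)$ and any $\delta$-thin sequence $\{G_k\}$ that depends
measurably on the chain.
\end{theorem}

\section{Preliminary results}\label{s4}

For a probability measure $\mu$ and $F\ge0$, let
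$\Ent_\mu(F):=\int F\log F\,d\mu-\int F\,d\mu\,\log\int F\,d\mu$.
Gross's logarithmic Sobolev inequality \cite{gr} states that
\begin{equation}\label{lsi}
\Ent_\mu(v^2)\le c_\mu\int|\nabla v|^2\,d\mu
\end{equation}
for $\mu=\gamma$, with $c_\gamma=2$. The normal distribution function is
$(2\pi)^{-1/2}$-Lipschitz, so \eqref{lsi} also holds with $c_\uu=1/\pi$ and
$c_{\uu*\uu*\uu}=3/\pi$. We also need Gaussian concentration (see \cite{le}):
if $|\nabla\phi|\le\Gamma$ and $s\in\R$, then
\begin{equation}\label{conc}
H_te^{s\phi}\le\exp\left(sH_t\phi+s^2\Gamma^2t\right).
\end{equation}

\begin{lemma}\label{l-small}
Let $Q$ be a cube of edge length $\ell$, let $\delta\in(0,1)$, and let
$G\subset Q$ satisfy $|G|\le\delta|Q|$. For any real-valued smooth $y$,
$$
\int_G|y-y_Q|^2\,dx\le\frac{\ell^2}{\log(1/\delta)}\int_Q|\nabla y|^2\,dx.
$$
\end{lemma}

\begin{proof}
We may assume that $\ell=1$. Let $v:=y-y_Q$ and $\psi:=\log(1/\delta)\one_G$,
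so that $\int_Qe^\psi\le2$. The entropy inequality gives
$\int_Qv^2\psi\le\Ent(v^2)+\log2\int_Qv^2$. Now use \eqref{lsi} and the
Poincar\'e inequality $\int_Qv^2\le\pi^{-2}\int_Q|\nabla v|^2$.
\end{proof}

Let $B_rf(x)$ denote the average of $f$ over the ball $B(x,r\sqrt n)$.

\begin{lemma}\label{l-ball}
\begin{itemize}
\item[\rm(i)] Under $\gamma$, the function $v(x):=\sqrt n\log(|x|^2/n)$ has a
density bounded by $C\exp(-c\min\{v^2,\sqrt n|v|\})$.
\item[\rm(ii)] There exists a probability measure $\kappa$ on $\R$ such that
$H_{r^2/2}=\int B_{re^u}\,d\kappa(u)$ for any $r>0$ and
$\int|u|\,d\kappa(u)\le Cn^{-1/2}$.
\item[\rm(iii)] If $f\ge0$, then $B_rf\le C\sqrt n\,H_{r^2/2}f$.
\item[\rm(iv)] The symbol of $B_r$ is $h(r|\xi|)$, where $h(0)=1$ and
$|h'|\le C$. If $N\in\N$ and $n\ge4N+10$, then
$|(s\partial_s)^jh(s)|\le C_N(1+s)^{-1}$ for $0\le j\le N$ and $s>0$.
\end{itemize}
\end{lemma}

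\begin{proof}
By Stirling's formula, the density in (i) is a bounded multiple of
$\exp(-\frac n2(e^u-1-u))$ with $u=v/\sqrt n$, which gives (i).
The identity $e^{-|x|^2/2}=\int_{|x|}^\infty\rho e^{-\rho^2/2}\,d\rho$
represents $\gamma$ as a mixture of the uniform measures on
$B(0,\rho)$, where $\rho$ is distributed as the length of a standard Gaussian
vector in $\R^{n+2}$. Thus (ii) follows from (i) in dimension $n+2$. On
$B(0,\sqrt n)$ the density of $\gamma$ is at least $(2\pi e)^{-n/2}$, and so
(iii) follows from Stirling's formula.

The function $h$ is the Fourier transform of the probability density
$g(y):=c_n(1-y^2/n)_+^{(n-1)/2}$, which has variance at most $1$, and
$c_n\le C$. For $n\ge4N+10$ and $j\le N+1$, differentiation gives
$|g^{(j)}(y)|\le C_N(1+|y|)^je^{-y^2/4}$. Hence $(-\partial_y y)^jg$ and its
derivative are bounded in $L^1(\R)$ for $j\le N$. The Fourier transform of
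$(-\partial_y y)^jg$ is $(s\partial_s)^jh$, and (iv) follows.
\end{proof}

Let $(p,b)$ be admissible. For small $\theta>0$, define
$$
\frac1p=\frac\theta2+\frac{1-\theta}{p_\theta}
\quad\text{and}\quad b_\theta:=\frac b{1-\theta}.
$$
By Remark \ref{r-open}, $(p_\theta,b_\theta)$ is admissible for any $\theta$
below a threshold determined by the data. We use the Stein--Weiss
interpolation theorem in the following form; see \cite[Chapter 5]{bl}.

\begin{lemma}\label{l-int}
If a linear operator has norm at most $N_0$ on $L^2$ and at most $N_1$ with
respect to $\|\cdot\|_{p_\theta,b_\theta}$, then it has norm at most
$N_0^\theta N_1^{1-\theta}$ with respect to $\|\cdot\|_{p,b}$. The same holds
for functions with values in finite-dimensional spaces $\ell^q$, the exponents
$1/q$ being interpolated in the same proportion.
\end{lemma}

\section{Proof of Theorem \ref{t-gen} based on Propositions
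\ref{p-lp}, \ref{p-heat}, and \ref{p-ball}}\label{s5}

In this section and the next, $(p,b)$ is an arbitrary admissible pair, and
constants may depend on its data. For $k\in\Z$, let
$$S_kf:=\nu_{2^k}*\nu_{2^k}*f\quad\text{and}\quad L_k:=S_k-S_{k+1}.$$
The first step is a Littlewood--Paley inequality adapted to $\nu$.

\begin{proposition}\label{p-lp}
One has
$\|\{S_kf\}\|_{p,b,\infty}+\|\{L_kf\}\|_{p,b,2}\lesssim\|f\|_{p,b}$.
\end{proposition}

The second step passes from $\nu$ to the heat semigroup, and the third from
the heat semigroup to balls.

\begin{proposition}\label{p-heat}
Let $q\in(1,\infty)$. For any finite family of times $t_i\in(0,\infty)$,
$$\|\{H_{t_i}f_i\}\|_{p,b,q}\le C_q\|\{f_i\}\|_{p,b,q}.$$
\end{proposition}

\begin{proposition}\label{p-ball}
Let $q\in(2,\infty)$. There exists $n_0$, depending only on $q$ and the data,
such that, for $n\ge n_0$ and any finite family of radii $r_i\in(0,\infty)$,
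$$\|\{B_{r_i}f_i\}\|_{p,b,q}\le C_q\|\{f_i\}\|_{p,b,q}.$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t-gen}, given Propositions
\ref{p-lp}--\ref{p-ball}]
Since $e^{pb}$ and $e^{-p'b}$ are locally integrable, density and Fatou's lemma
allow us to assume that $f\in C_c^\infty$. Sums and suprema over $k$ may first
be restricted to a finite range, because all bounds are uniform in that range.
Fix $\theta\in(0,1)$ such that $(p_\theta,b_\theta)$ is admissible.

The product structure of $\nu$ gives
$$
1-C|\xi|^2\le|\widehat\nu(\xi)|^2\le\prod_{i=1}^n(1+c\xi_i^2)^{-1}
\le(1+c|\xi|^2)^{-1}.
$$
Hence $\sum_kL_k=I$ strongly on $L^2$, and the symbol of $L_k$ is bounded by
$C\omega(2^k|\xi|)$. We also note that
\begin{equation}\label{omega}
\omega(s)\,\omega(2^ls)\le2^{-|l|}\quad\text{and}\quad
\sum_{k\in\Z}\omega(2^ks)^{1/2}\le C.
\end{equation}

{\bf Step 1. The Riesz transforms.} Write $\cR=\sum_kU_k$, where
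$$U_k:=\frac1{\sqrt\pi}\int_{4^k}^{4^{k+1}}\sqrt t\,\nabla H_t\,\frac{dt}t.$$
The symbol of $U_k$ is bounded by $C\omega(2^k|\xi|)$. Pairing the identity
$\sqrt{2t}\,\nabla H_tf(x)=\int zf(x+\sqrt{2t}z)\,d\gamma(z)$ with a unit vector
and using H\"older's inequality, we find that, for any $a>1$,
$$\sqrt t\,|\nabla H_tf|\le C_a(H_t|f|^a)^{1/a}.$$
Choose $a\in(1,2)$ such that $(p_\theta/a,ab_\theta)$ is admissible.
Minkowski's inequality and Proposition \ref{p-heat} with $q=2/a$ then give
\begin{equation}\label{Uk}
\|\{U_kf_k\}\|_{p_\theta,b_\theta,2}\lesssim\|\{f_k\}\|_{p_\theta,b_\theta,2}.
\end{equation}

Now $\cR=\sum_{l,m\in\Z}\cR_{l,m}$ with $\cR_{l,m}:=\sum_kL_{k+m}U_kL_{k+l}$.
By \eqref{omega}, the norm of $\cR_{l,m}$ on $L^2$ is at most
$C2^{-(|l|+|m|)/4}$. By the Khintchine--Kahane inequality, the square function
estimate of Proposition \ref{p-lp} extends to $\mathbb C^n$-valued functions,
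with a constant independent of $n$. For such a function $g$, it follows from
\eqref{Uk} that
$$
|\langle\cR_{l,m}f,g\rangle|
\le\|\{U_kL_{k+l}f\}\|_{p_\theta,b_\theta,2}
\|\{L_{k}g\}\|_{p_\theta',-b_\theta,2}
\lesssim\|f\|_{p_\theta,b_\theta}\|g\|_{p_\theta',-b_\theta}.
$$
Lemma \ref{l-int} yields
$\|\cR_{l,m}f\|_{p,b}\lesssim2^{-\theta(|l|+|m|)/4}\|f\|_{p,b}$, which is
summable in $l$ and $m$.

{\bf Step 2. The maximal operator.} We may assume that $f\ge0$. For $k\in\Z$,
$m\in\N$, and $1\le i\le2^m$, let
$$
W_{k,0,1}:=B_{2^k}-S_k\quad\text{and}\quad
W_{k,m,i}:=B_{2^{k+i2^{-m}}}-B_{2^{k+(i-1)2^{-m}}}.
$$
The binary expansion of $\log_2r$ and the continuity of $r\mapsto B_rf(x)$
show that
$$
\cM f\le\sup_kS_kf+\sum_{m\in\Z_+}\sup_{k,i}|W_{k,m,i}f|
\le\sup_kS_kf+\sum_{m\in\Z_+}\sum_{l\in\Z}\|T_{l,m}f\|_{\ell^\infty}
$$
almost everywhere, where $T_{l,m}f:=\{W_{k,m,i}L_{k+l}f\}_{k,i}$.
By Lemma \ref{l-ball}(iv), the symbol of $W_{k,m,i}$ is bounded by
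$C2^{-m}\omega(2^k|\xi|)$. Thus, by Plancherel's theorem and \eqref{omega},
$$
\|T_{l,m}f\|_{2,0,\infty}\le\|T_{l,m}f\|_{2,0,2}
\lesssim2^{-m/2}2^{-|l|/2}\|f\|_{L^2}.
$$
On the other hand, let $q:=4/\theta$. Propositions \ref{p-ball} and \ref{p-lp}
give
$$
\|T_{l,m}f\|_{p_\theta,b_\theta,\infty}
\lesssim2^{m/q}\|\{L_kf\}\|_{p_\theta,b_\theta,q}
\lesssim2^{\theta m/4}\|f\|_{p_\theta,b_\theta}.
$$
For $m=0$ we also used here that $|S_kL_{k+l}f|\le S_k(\sup_j|L_jf|)$.
By Lemma \ref{l-int},
$$\|T_{l,m}f\|_{p,b,\infty}\lesssim2^{-\theta m/4}2^{-\theta|l|/2}\|f\|_{p,b}.$$
We sum over $l$ and $m$ and apply Proposition \ref{p-lp} to $\sup_kS_kf$.
Theorem \ref{t-gen} follows.
\end{proof}

\section{Proofs of Propositions \ref{p-lp}, \ref{p-heat}, and
\ref{p-ball}}\label{s6}

We start with a known weighted martingale inequality. We include its proof,
which is Lacey's argument \cite{la}.

\begin{lemma}\label{l-mart}
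Let $\cF_1\subset\cdots\subset\cF_N$ be $\sigma$-algebras on a measure space
whose measure is $\sigma$-finite on $\cF_1$, and let $E_i$ be the corresponding
conditional expectations. Suppose that $\alpha>p$, $\beta>p'$, and
$(E_ie^{\alpha b})^{1/\alpha}(E_ie^{-\beta b})^{1/\beta}\le D$ for any $i$.
Then, for any signs $\epsilon_i$ and any $q\in[1,\infty]$,
\begin{gather}
\Big\|\max_iE_i|f|\Big\|_{p,b}
+\bigg\|\sum_{i=2}^N\epsilon_i(E_i-E_{i-1})f\bigg\|_{p,b}
\le C\|f\|_{p,b},\label{m1}\\
\|\{E_if_i\}\|_{p,b,q}\le C\|\{f_i\}\|_{p,b,q},\label{m2}
\end{gather}
where $C$ depends only on $p,\alpha,\beta$, and $D$.
\end{lemma}

\begin{proof}
By localization to sets in $\cF_1$, we may work on a probability space and
assume that $f$ is integrable. Let
$T_k:=\sum_{i=2}^k\epsilon_i(E_i-E_{i-1})f$ and $\tau_0:=1$. Let $\tau_{j+1}$
be the first $k>\tau_j$ such that
$$E_k|f|+|T_k-T_{\tau_j}|>C_0E_{\tau_j}|f|,$$
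and let $\tau_{j+1}:=\infty$ if there is none. By the weak type $(1,1)$
inequalities of Doob and of Burkholder \cite{bu}, we can fix an absolute
constant $C_0\ge1$ such that
$\PP(\tau_{j+1}=\infty\mid\cF_{\tau_j})\ge1/2$ on $\{\tau_j<\infty\}$.
The increment of $T_k$ at time $\tau_{j+1}$ is at most
$E_{\tau_{j+1}}|f|+C_0E_{\tau_j}|f|$ in modulus. Therefore
$$
F:=\max_kE_k|f|+|T_N|\lesssim\sum_j\one_{\{\tau_j<\infty\}}E_{\tau_j}|f|.
$$
The sets $\{\tau_j<\infty=\tau_{j+1}\}$ are disjoint. So, for any $g\ge0$,
\begin{align*}
\int Fg&\lesssim\sum_j\int_{\{\tau_j<\infty\}}E_{\tau_j}|f|\,E_{\tau_j}g
\le2\int\max_k\left(E_k|f|\,E_kg\right)\\
&\le2D\int\max_k\big(E_k|e^bf|^{\beta'}\big)^{1/\beta'}
\max_k\big(E_k|e^{-b}g|^{\alpha'}\big)^{1/\alpha'}
\lesssim\|f\|_{p,b}\|g\|_{p',-b}.
\end{align*}
The last step is Doob's inequality, which applies because $\beta'<p$ and
$\alpha'<p'$. This proves \eqref{m1}, and hence \eqref{m2} for $q=\infty$.
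The case $q=1$ is dual to the case $q=\infty$ for $(p',-b)$, and the other
cases follow by interpolation.
\end{proof}

We apply this lemma through Rota's dilation. Let $\mu^1,\ldots,\mu^N$ be
symmetric probability measures on $\R^n$ such that each $\mu^i$, $i<N$, is the
convolution of $\mu^{i+1}$ with a probability measure. On a probability space
$\Omega$, choose random vectors $V_i$ with law $\mu^i$ such that
$V_N,V_{N-1}-V_N,\ldots,V_1-V_2$ are independent. On $\R^n\times\Omega$, let
$Y_i:=x+V_i$ and let $\cF_i$ be generated by $Y_1,\ldots,Y_i$. The translation
invariance of Lebesgue measure shows that, for functions $f$ of $x$,
\begin{equation}\label{rota}
E_if=(\mu^i*f)(Y_i),\qquad
\int_\Omega E_if\,d\PP=\mu^i*\mu^i*f,\qquad
\int_{\R^n\times\Omega}f(Y_i)=\int_{\R^n}f.
\end{equation}
For both choices of $\nu$, the measure $\nu_{2r}$ is the convolution of $\nu_r$
with a probability measure. Indeed, this is clear for $\gamma$, and $\uu_2$ is
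the convolution of $\uu$ with the uniform measure on $\{-1/2,1/2\}^n$.

\begin{proof}[Proof of Proposition \ref{p-lp}]
Let the $\mu^i$ be the measures $\nu_{2^k}$, with $k$ decreasing through a
finite range. By \eqref{adm} and \eqref{rota}, Lemma \ref{l-mart} applies.
Since $b$ depends only on $x$, integration over $\Omega$ does not increase
$\|\cdot\|_{p,b}$. Thus \eqref{m1} bounds both $\max_k|S_kf|$ and
$\sum_k\epsilon_kL_kf$, and Khintchine's inequality gives the square function
estimate.
\end{proof}

For $\nu=\uu*\uu*\uu$, we compare the heat kernel with $\nu$ by
hypercontractivity rather than by a pointwise bound on kernels. An entropy
version of the next lemma appears in \cite{ccsw}.

\begin{lemma}\label{l-hyp}
Let $a\in(1,2)$, $r>0$, and $t\ge r^2/(a-1)$. For any $f\ge0$,
$$\left[\nu_r*(H_tf)^2\right]^{1/2}\le\left[H_t(\nu_r*f^a)\right]^{1/a}
\quad\text{on }\R^n.$$
\end{lemma}

\begin{proof}
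By scaling and approximation, we may assume that $r=1$ and that $f$ is smooth,
bounded with all its derivatives, and bounded away from zero. For $q\ge a$, let
$$
u:=H_tf,\qquad F:=\nu*u^q,\qquad J:=\nu*(u^{q-2}|\nabla u|^2),\qquad
\Phi:=F^{a/q}.
$$
We have $(\partial_t-\Delta)F=-q(q-1)J$, and $|\nabla F|^2\le q^2FJ$ by the
Cauchy--Schwarz inequality. Hence, for fixed $q$,
$$
(\partial_t-\Delta)\Phi
=\frac aqF^{\frac aq-1}
\left[-q(q-1)J+\Big(1-\frac aq\Big)\frac{|\nabla F|^2}F\right]
\le-a(a-1)F^{\frac aq-1}J.
$$
Since $c_\nu\le2$, inequality \eqref{lsi} for $v=u^{q/2}(x-\cdot)$ gives
$$
\partial_q\Phi=\frac a{q^2}F^{\frac aq-1}\Ent_\nu\left(u^q(x-\cdot)\right)
\le\frac a2F^{\frac aq-1}J.
$$
So, with $q=q(t):=a+2(a-1)t$, the function $\Phi$ is a bounded subsolution of
the heat equation. By the maximum principle, $\Phi\le H_t(\nu*f^a)$. Since
$q(t)\ge2$ for $t\ge1/(a-1)$, the lemma follows from H\"older's inequality.
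\end{proof}

\begin{lemma}\label{l-smooth}
Let $(p,b)$ be admissible and let $T>0$. If $0<t\le4Tr^2$, then
$$
\left[H_t(\nu_r*e^{\alpha b})\right]^{1/\alpha}
\left[H_t(\nu_r*e^{-\beta b})\right]^{1/\beta}\le C,
$$
where $C$ depends only on $T$ and the data.
\end{lemma}

\begin{proof}
We may assume that $r=1$. Let $\phi:=\nu*b$. Since
$y^2\le e^{\alpha y}+e^{-\beta y}$ on $\R$, \eqref{adm2} gives
$$\int|b(x-z)-\phi(x)|^2\,d\nu(z)\le D^\alpha+D^\beta.$$
The density of $\nu$ is $\rho(z)=\prod_i\rho_1(z_i)$, where $\rho_1$ is the
normal density or the quadratic B-spline. In both cases $\rho_1\in C^1$ and
$I:=\int(\rho_1')^2/\rho_1<\infty$. Under $\nu$, the variables
$\rho_1'(z_i)/\rho_1(z_i)$ are independent and centered. Hence
$\int(e\cdot\nabla\rho)^2/\rho=I$ for any unit vector $e$, and
$$
|e\cdot\nabla\phi(x)|^2
=\left|\int[b(x-z)-\phi(x)]\,e\cdot\nabla\rho(z)\,dz\right|^2
\le I(D^\alpha+D^\beta)=:\Gamma^2.
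$$
By \eqref{adm2} and \eqref{conc}, the quantity in the lemma is at most
$D^2\exp((\alpha+\beta)\Gamma^2t)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-heat}]
Choose $a\in(1,\min\{q,q'\})$ such that $(p/a,ab)$ and $(p'/a,-ab)$ are
admissible, and let $T:=1/(a-1)$. Denote the times by
$2t_1\ge\cdots\ge2t_N$. Let $r_i$ be the integer power of $2$ with
$Tr_i^2\le t_i<4Tr_i^2$, and let $\mu^i:=H_{t_i}\nu_{r_i}$. Both $t_i$ and
$r_i$ are nonincreasing, so Rota's dilation applies to these measures. By
Lemma \ref{l-smooth}, Lemma \ref{l-mart} applies to the resulting filtration
and to both pairs above.

Let $f_i,g_i\ge0$. The Cauchy--Schwarz inequality, Lemma \ref{l-hyp}, and
\eqref{rota} give
\begin{align*}
\int_{\R^n}g_i\,H_{2t_i}f_i
&=\int_{\R^n}\nu_{r_i}*(H_{t_i}f_i\cdot H_{t_i}g_i)\\
&\le\int_{\R^n}(\mu^i*f_i^a)^{1/a}(\mu^i*g_i^a)^{1/a}
=\int_{\R^n\times\Omega}(E_if_i^a)^{1/a}(E_ig_i^a)^{1/a}.
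\end{align*}
By H\"older's inequality and \eqref{m2}, the sum over $i$ is at most
$$
\|\{E_if_i^a\}\|_{p/a,\,ab,\,q/a}^{1/a}\,
\|\{E_ig_i^a\}\|_{p'/a,\,-ab,\,q'/a}^{1/a}
\lesssim\|\{f_i\}\|_{p,b,q}\|\{g_i\}\|_{p',-b,q'}.
$$
Proposition \ref{p-heat} follows by duality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-ball}]
Choose $\theta\in(0,2/q)$ such that $(p_\theta,b_\theta)$ is admissible, and
define $q_1\in(2,\infty)$ by $1/q=\theta/2+(1-\theta)/q_1$. Fix an integer
$N\ge1/\theta$ and let $n\ge4N+10$. For a family of operators
$X=\{X_r\}_{r>0}$, let $(\mathcal KX)_r:=\int X_{re^u}\,d\kappa(u)$, with
$\kappa$ as in Lemma \ref{l-ball}(ii). Define
\begin{equation}\label{rem}
X_r:=\left((I-\mathcal K)^NB\right)_r
=B_r+\sum_{j=1}^N(-1)^j\binom Nj(\mathcal K^jB)_r.
\end{equation}
For $j\ge1$, the operator $(\mathcal K^jB)_r$ is an average of heat operators.
By Minkowski's inequality, these operators satisfy the estimate of
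Proposition \ref{p-heat} for any admissible pair. It therefore suffices to
estimate the map $\{f_i\}\mapsto\{X_{r_i}f_i\}$.

By \eqref{rem}, Lemma \ref{l-ball}(iii), and Proposition \ref{p-heat}, its norm
with respect to $\|\cdot\|_{p_\theta,b_\theta,q_1}$ is at most $C\sqrt n$.
The symbol of $X_r$ is an average of $N$-fold differences of
$u\mapsto h(re^u|\xi|)$, whose steps are independent with law $\kappa$. By (ii)
and (iv) of Lemma \ref{l-ball}, it is bounded by
$$
\left(\int|u|\,d\kappa(u)\right)^N\sup_{s>0}|(s\partial_s)^Nh(s)|\le Cn^{-N/2}.
$$
So the norm of our map on $L^2(\ell^2)$ is at most $Cn^{-N/2}$. By Lemma
\ref{l-int}, its norm with respect to $\|\cdot\|_{p,b,q}$ is at most
$Cn^{(1-\theta N)/2}\le C$.
\end{proof}

\section{Proof of Theorem \ref{t-grid} based on Proposition
\ref{p-chain}}\label{s7}

For $m\in\N$, let $Z(m):=\{k/m:\ 0<k<m\}$ be the set of interior grid points.
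Thus $Z(1)=\emptyset$ and $\dist(x,Z(1))=\infty$. We need a random chain that
usually has a term near any prescribed scale, while the grid of that term
usually avoids any prescribed point. This is a one-dimensional statement.

\begin{proposition}\label{p-chain}
For any $\varepsilon\in(0,1/2)$, there exist a constant $\Lambda\ge1$, a random
chain, and random terms $\widetilde m_j$, $j\in\Z_+$, of this chain such that,
for any $j\in\Z_+$ and $x\in[0,1]$,
$$
\widetilde m_j\le\max\{1,2^{j-1}\},\qquad
\PP\left(\widetilde m_j<2^j/\Lambda\right)\le2\varepsilon,\qquad
\PP\left(\dist(x,Z(\widetilde m_j))\le2^{-j}\right)\le2\varepsilon.
$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t-grid}, given Proposition \ref{p-chain}]
We use the chain of Proposition \ref{p-chain}. In this proof $\|\cdot\|$ is the
norm of $L^2(Q_0)$, and implicit constants are absolute. Since
$\sum_k\|d_kf\|^2\le\|f\|^2$, we may assume that $f$ is a finite real linear
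combination of the functions $\prod_i\cos(\pi\xi_ix_i)$ with
$\xi\in\Z_+^n\setminus\{0\}$. Write $f=\sum_{j\in\Z_+}f_j$, where $f_j$ contains
the terms with $2^j\le|\xi|<2^{j+1}$.

{\bf Step 1.} We modify $f_j$ so that it has mean zero on each cube of
$\cD(\widetilde m_j)$. The vector field $U_j:=\nabla\Delta^{-1}f_j$ satisfies
$\dv U_j=f_j$ and
\begin{equation}\label{Uj}
2^j\|U_j\|+\|\nabla U_j\|+2^{-j}\|\Delta U_j\|\lesssim\|f_j\|.
\end{equation}
Its component $U_{j,i}$ vanishes when $x_i\in\{0,1\}$. Fix
$\psi\in C_c^\infty(-1,1)$ with $\psi(0)=1$, and let
$$
\zeta_j(s):=\sum_{z\in Z(\widetilde m_j)}\psi(2^j(s-z))
\quad\text{and}\quad
I_j:=\left\{s\in[0,1]:\ \dist(s,Z(\widetilde m_j))\le2^{-j}\right\}.
$$
The summands have disjoint supports in $(0,1)$, and so
$|\zeta_j^{(l)}|\lesssim2^{jl}\one_{I_j}$ for $l\in\{0,1,2\}$. Define
$$
W_j:=\left(\zeta_j(x_i)U_{j,i}\right)_{i=1}^n
\quad\text{and}\quad g_j:=f_j-\dv W_j=\dv(U_j-W_j).
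$$
The normal component of $U_j-W_j$ vanishes on every face of every cube of
$\cD(\widetilde m_j)$. By the divergence theorem,
$\Pi_{\widetilde m_j}g_j=0$. Since $\widetilde m_j$ is a term of the chain,
\begin{equation}\label{vanish}
d_kg_j=0\quad\text{whenever }m_k<\widetilde m_j.
\end{equation}

{\bf Step 2.} We show that the modification is small on average. Let
$a_j^2:=4^j\|W_j\|^2+4^{-j}\|\Delta W_j\|^2$. Each component of $U_j$ was cut
off in one variable only, so that
$$
\Delta W_{j,i}=\zeta_j(x_i)\Delta U_{j,i}+2\zeta_j'(x_i)\partial_iU_{j,i}
+\zeta_j''(x_i)U_{j,i}.
$$
Consequently,
$$
a_j^2\lesssim\sum_{i=1}^n\int_{Q_0}\one_{I_j}(x_i)
\left(4^j|U_{j,i}|^2+|\partial_iU_{j,i}|^2+4^{-j}|\Delta U_{j,i}|^2\right)dx.
$$
Only the set $I_j$ is random here. Thus \eqref{Uj} and Proposition
\ref{p-chain} give
\begin{equation}\label{aj}
a_j\lesssim\|f_j\|\quad\text{and}\quad
\EE\,a_j^2\lesssim\varepsilon\|f_j\|^2.
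\end{equation}

Extend $\zeta_j$ from $[0,1]$ to an even $2$-periodic function. Each $W_{j,i}$
then becomes a smooth function on the torus $(\R/2\Z)^n$, odd in $x_i$ and even
in the other variables. So norms on $Q_0$ can be computed by Plancherel's
theorem on this torus, with frequencies $\xi\in\pi\Z^n$. Since
$\sum_js^2/(4^j+4^{-j}s^4)\lesssim1$ for $s\ge0$, the Cauchy--Schwarz inequality
shows that, for any $J\subset\Z_+$,
\begin{equation}\label{orth}
\bigg\|\sum_{j\in J}\dv W_j\bigg\|^2
\le\sum_\xi\bigg(\sum_j|\xi|\,|\widehat W_j(\xi)|\bigg)^2
\lesssim\sum_ja_j^2.
\end{equation}
In the same way,
\begin{equation}\label{gradg}
\|\nabla g_j\|\le\|\nabla f_j\|+\|\Delta W_j\|\lesssim2^j\|f_j\|.
\end{equation}
Now let $J:=\{j:\ \widetilde m_j\ge2^j/\Lambda\}$ and $g:=\sum_{j\in J}g_j$.
Then $f-g=\sum_{j\notin J}f_j+\sum_{j\in J}\dv W_j$. By the orthogonality of
the $f_j$, Proposition \ref{p-chain}, \eqref{aj}, and \eqref{orth},
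\begin{equation}\label{err}
\EE\sum_k\|d_k(f-g)\|^2\le\EE\|f-g\|^2\lesssim\varepsilon\|f\|^2.
\end{equation}

{\bf Step 3.} We estimate the contribution of $g$. By \eqref{vanish}, we have
$d_kg=d_ky_k$, where $y_k$ is the sum of the $g_j$ with $j\in J$ and
$2^j\le\Lambda m_k$. Since $G_k$ is a union of cubes of $\cD(m_{k+1})$, Jensen's
inequality and Lemma \ref{l-small} give
$$
\int_{G_k}|d_kg|^2\le\sum_{Q\in\cD(m_k)}\int_{G_k\cap Q}|y_k-(y_k)_Q|^2
\le\frac{\|\nabla y_k\|^2}{m_k^2\log(1/\delta)}.
$$
As $m_{k+1}\ge2m_k$, the matrix with entries
$2^jm_k^{-1}\one_{\{2^j\le\Lambda m_k\}}$ has row and column sums at most
$2\Lambda$. By \eqref{gradg} and Schur's test,
$\sum_km_k^{-2}\|\nabla y_k\|^2\lesssim\Lambda^2\|f\|^2$. Together with
\eqref{err}, this gives
$$
\EE\sum_k\int_{G_k}|d_kf|^2
\lesssim\left(\varepsilon+\frac{\Lambda^2}{\log(1/\delta)}\right)\|f\|^2.
$$
Taking $\delta:=\exp(-\Lambda^2/\varepsilon)$ and then renaming $\varepsilon$,
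we obtain Theorem \ref{t-grid}.
\end{proof}

\section{Proof of Proposition \ref{p-chain}}\label{s8}

In this section $p$ denotes a prime. Most steps of our chain multiply by a
prime from a fixed finite set. Occasionally a step multiplies by a large random
prime. The two lemmas below treat these two kinds of steps.

\begin{lemma}\label{l-sm}
For any $\varepsilon\in(0,1/2)$, there exist a constant $C_\varepsilon$ and
random positive integers $a(s)$, $s\ge0$, such that $a(s)$ divides $a(s')$ for
$s\le s'$, $e^s/C_\varepsilon\le a(s)\le e^s$, and
$$
\PP\left(\dist(x,Z(a(s)))\le e^{-u}/3\right)\le2\varepsilon
\quad\text{whenever }x\in[0,1]\text{ and }0<s\le(1-\varepsilon)u.
$$
\end{lemma}

\begin{lemma}\label{l-pr}
Let $M\ge2$ and let $p$ be chosen uniformly among the primes in $(M,2M]$. For
any $y\in\R$ and $\eta>0$,
$$
\PP\left(|py-k|\le\eta\text{ for some }k\in\Z\setminus p\Z\right)
\le C\left(\eta^{1/4}+M^{-1/16}\right),
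$$
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p-chain}, given Lemmas \ref{l-sm} and
\ref{l-pr}]
Let $a(s)$ be given by Lemma \ref{l-sm} with $\varepsilon/2$ in place of
$\varepsilon$. Let $K\ge4$ and $T\ge2/\varepsilon$ be large constants. Choose
$\tau$ uniformly in $[0,1]$, independently of $a(\cdot)$, and let
$$s_l:=T2^{l+\tau}\quad\text{and}\quad N_l:=e^{\varepsilon s_l},
\qquad l\in\Z_+.$$
Thus $N_{l+1}=N_l^2$. Let $P_0:=1$. For $l\in\N$, given all previous choices,
let $M_l:=N_l/P_{l-1}$, choose $p_l$ uniformly among the primes in
$(M_l,2M_l]$, and let $P_l:=P_{l-1}p_l$. Then
$$
N_l<P_l\le2N_l\quad\text{and}\quad
M_l\ge N_{l-1}/2\ge\tfrac12\exp(\varepsilon T2^{l-1})\ge2.
$$
Let $l(s)$ be the number of $l\in\N$ with $s_l\le s$. Our chain consists of the
distinct values of $a(s)P_{l(s)}$, $s\ge0$.

Fix $j\in\Z_+$ and let $u:=\log(2^j/K)$. If there exists $l\in\N$ with
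\begin{equation}\label{good}
(1+\varepsilon)s_l<u<s_{l+1},
\end{equation}
then let $s:=u-\varepsilon s_l\in(s_l,s_{l+1})$ and $\widetilde m_j:=a(s)P_l$.
Otherwise let $\widetilde m_j:=1$. Under \eqref{good} we have $e^sN_l=e^u$, and
therefore
$$e^u/C_{\varepsilon/2}\le\widetilde m_j\le2e^u\le2^{j-1}.$$
If $u\ge4T$, then \eqref{good} fails only when
$u\in[s_l,(1+\varepsilon)s_l]$ for some $l$. This event has probability at most
$\log_2(1+\varepsilon)\le2\varepsilon$. If $u<4T$, then $2^j<Ke^{4T}$. So the
first two assertions hold with $\Lambda:=K\max\{C_{\varepsilon/2},e^{4T}\}$.

For the third assertion, we condition on $\tau$. We may assume \eqref{good},
and then $l$ and $s$ are fixed. With $c_i:=a(s)P_{i-1}$, we have
$$
Z(\widetilde m_j)=Z(a(s))\cup\bigcup_{i=1}^l\left[Z(c_ip_i)\setminus Z(c_i)\right].
$$
Since $s_l>u/2$, we have $s\le(1-\varepsilon/2)u$. Also $2^{-j}\le e^{-u}/3$.
By Lemma \ref{l-sm}, the point $x$ lies within $2^{-j}$ of $Z(a(s))$ with
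probability at most $\varepsilon$. If $x$ lies within $2^{-j}$ of
$Z(c_ip_i)\setminus Z(c_i)$, then, for some $k\in\Z\setminus p_i\Z$,
$$
|p_ic_ix-k|\le c_ip_i2^{-j}\le\frac{2N_i}{KN_l}\le\frac{2^{i-l+1}}K.
$$
We condition on $a(\cdot)$ and $p_1,\ldots,p_{i-1}$ and apply Lemma \ref{l-pr}
with $y=c_ix$. The total probability of these $l$ events is at most
$$
C\sum_{i=1}^l\left[\left(2^{i-l}/K\right)^{1/4}
+\exp\left(-\varepsilon T2^{i-5}\right)\right].
$$
This is at most $\varepsilon$, uniformly in $l$, once $K$ and $T$ are large
enough. Proposition \ref{p-chain} follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l-sm}]
Choose an integer $J\ge2$ with $(1-\varepsilon)^{J-1}\le\varepsilon$. Fix
$\lceil1/\varepsilon\rceil$ disjoint sets, each consisting of $J$ primes, and
let $C_\varepsilon$ be the product of all these primes. Pick one of the sets,
say $\{q_1,\ldots,q_J\}$, uniformly at random. Independently, pick
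$(\vartheta_1,\ldots,\vartheta_J)$ uniformly in the simplex
$\{\vartheta_i\ge0,\ \sum_i\vartheta_i=1\}$. The integers
$$a(s):=\prod_{i=1}^Jq_i^{\lfloor s\vartheta_i/\log q_i\rfloor}$$
have the required divisibility and size.

Let $\mathcal N$ be the set of denominators of the reduced fractions in $(0,1)$
that lie within $e^{-u}/3$ of $x$. We must estimate the probability that some
$r\in\mathcal N$ divides $a(s)$. Distinct fractions with denominators $r$ and
$r'$ differ by at least $1/\operatorname{lcm}(r,r')$. Hence
\begin{equation}\label{lcm}
\operatorname{lcm}(r,r')>e^u\quad\text{for any distinct }r,r'\in\mathcal N.
\end{equation}
In particular, at most one $r\in\mathcal N$ satisfies $r\le e^{u/2}$. Since
$r\ge2$, it can divide $a(s)$ only if its least prime factor belongs to the
chosen set. This has probability at most $\varepsilon$.

For the remaining $r$, we condition on the chosen set. Only the products
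$r=\prod_iq_i^{v_i}$ matter. Such an $r$ divides $a(s)$ if and only if
$\vartheta_i\ge v_i\log q_i/s$ for any $i$, and so
$$\PP\left(r\text{ divides }a(s)\right)=\left(1-\frac{\log r}s\right)_+^{J-1}.$$
If $\sigma:=(\log r)/u\ge1/2$, then
$$1-\frac{\log r}s\le1-\sigma-\varepsilon\sigma\le(1-\varepsilon)(1-\sigma).$$
Therefore
$\PP(r\text{ divides }a(s))\le\varepsilon\,\PP(r\text{ divides }a(u))$.
By \eqref{lcm} and $a(u)\le e^u$, the events on the right-hand side are disjoint
for $r\in\mathcal N$. Summing over $r$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l-pr}]
We use the Brun--Titchmarsh inequality \cite[Theorem 2]{mv}: if $z>0$ and
$H>r$, then a reduced residue class modulo $r$ contains at most
$2H/(\varphi(r)\log(H/r))$ primes of $(z,z+H]$. Here $\varphi$ is Euler's
function. By Chebyshev's estimate, $(M,2M]$ contains at least $cM/\log M$
primes. By monotonicity in $\eta$, it thus suffices to show that, for $M$ large
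and $M^{-1/4}\le\eta\le1/4$, the number $X$ of primes in question satisfies
$X\lesssim\eta^{1/4}M/\log M$.

By Dirichlet's approximation theorem, $y=a/r+\vartheta$ with $\gcd(a,r)=1$,
$1\le r\le\sqrt M$, and $|\vartheta|\le1/(r\sqrt M)$. For $p$ and $k$ as in the
lemma, let $v:=ap-kr$. Since $p>r$ and $p\nmid k$,
\begin{equation}\label{v}
v\ne0,\qquad\gcd(v,r)=1,\qquad|v+pr\vartheta|\le\eta r.
\end{equation}

{\bf Case 1: $r>\eta^{-1/2}$.} Let $H:=\eta r\sqrt M$, so that $H\le M$ and
$H/r\ge M^{1/4}$. Cover $(M,2M]$ by at most $2M/H$ intervals $(z,z+H]$. If $p$
lies in one of them, then $|v+zr\vartheta|\le2\eta r$ by \eqref{v}. By M\"obius
inversion, at most $4\eta\varphi(r)+d(r)$ integers $v$ coprime to $r$ satisfy
this inequality, where $d(r)$ is the number of divisors of $r$. Each such $v$
determines $p$ modulo $r$. Since $d(r)/\varphi(r)\lesssim r^{-1/2}$,
$$
X\lesssim\frac MH\left[\eta\varphi(r)+d(r)\right]\frac H{\varphi(r)\log M}
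\lesssim\eta^{1/4}\frac M{\log M}.
$$

{\bf Case 2: $r\le\eta^{-1/2}$.} Let $\rho:=r|\vartheta|\le M^{-1/2}$. By
\eqref{v}, $\big||v|-p\rho\big|\le\eta^{1/2}\le1/2$. Since $v\ne0$, this forces
$\rho>0$ and $1\le|v|\le4M\rho$. So $p$ lies in one of at most $4M\rho$
intervals of length $2\eta^{1/2}/\rho\ge M^{1/4}$. The Brun--Titchmarsh
inequality with modulus $1$ gives $X\lesssim\eta^{1/2}M/\log M$. The lemma is
proved.
\end{proof}

\section{Applications to cubes and balls}\label{s9}

\subsection{The Calder\'on--Zygmund decomposition and Gehring's lemma}

\begin{proof}[Proof of Theorem \ref{t-cz}]
We may assume that $Q_0=[0,1)^n$. Apply Theorem \ref{t-grid} with a small
number $\varepsilon_1$, and let $A:=\max\{4,1/\delta\}$. For each realization of
the chain, let $Q_1,Q_2,\ldots$ be the maximal cubes $Q\in\bigcup_k\cD(m_k)$
with $f_Q>\lambda$. They are disjoint proper subcubes of $Q_0$. By martingale
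convergence, $f\le\lambda$ almost everywhere outside them.

Let $G_k$ be the union of those $Q_i\in\cD(m_{k+1})$ for which
$f_{Q_i}>A\lambda$. If $Q\in\cD(m_k)$ meets $G_k$, then $f_Q\le\lambda$ by
maximality, and hence $|G_k\cap Q|\le|Q|/A$. So the sets $G_k$ are disjoint and
form a $\delta$-thin sequence. With these sets fixed, consider the linear
operator
$$Tg:=\sum_k\one_{G_k}d_kg$$
from $L^q(Q_0)$ to $L^q(\PP\otimes dx)$. By Theorem \ref{t-grid}, its norm is at
most $\varepsilon_1^{1/2}$ for $q=2$. By Doob's inequality, it is at most $2q'$
for any $q\in(1,\infty)$. By the Riesz--Thorin theorem, we can choose
$\varepsilon_1$, depending only on $p$ and $\varepsilon$, such that
$\EE\|Tg\|_{L^p}^p\le2^{-p}\varepsilon\|g\|_{L^p}^p$.

Now take $g:=(f-\lambda)_+$, so that $f-\lambda\le g\le f$. On a cube $Q_i$ with
$f_{Q_i}>A\lambda$, we have $Tg\ge f_{Q_i}-2\lambda\ge f_{Q_i}/2$. Thus
\eqref{cz} holds in expectation, and hence for some realization of the chain.
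\end{proof}

\begin{proof}[Proof of Theorem \ref{t-geh}]
We may assume that $|Q_0|=1$ and $f_{Q_0}=1$. For $\lambda\ge1$, apply Theorem
\ref{t-cz} with $\varepsilon:=1/(2D)$. Using the hypothesis on each $Q_i$, we
obtain
$$
\int_{\{f>\lambda\}}f^p\le D\sum_{i\ge1}|Q_i|(f_{Q_i})^p
\le D(A\lambda)^{p-1}\sum_{i\ge1}\int_{Q_i}f+\frac12\int_{\{f>\lambda\}}f^p.
$$
Since $f_{Q_i}>\lambda$, we have
$\int_{Q_i}f\le2\int_{Q_i\cap\{f>\lambda/2\}}f$. So, with $C_1:=4DA^{p-1}$,
$$\int_{\{f>\lambda\}}f^p\le C_1\lambda^{p-1}\int_{\{f>\lambda/2\}}f.$$
The rest is Gehring's argument. Let $N>1$, $F:=\min\{f,N\}$, and
$\eta\in(0,1]$. Then
\begin{align*}
\int_{Q_0}f^pF^\eta
&\le D+\eta\int_1^N\lambda^{\eta-1}\int_{\{f>\lambda\}}f^p\,dx\,d\lambda\\
&\le D+C_1\eta\int_{Q_0}f\int_0^{2F}\lambda^{p+\eta-2}\,d\lambda\,dx
\le D+\frac{2^pC_1\eta}{p-1}\int_{Q_0}f^pF^\eta.
\end{align*}
Choose $\eta$ such that $2^pC_1\eta\le(p-1)/2$. The last integral is finite, so
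$\int_{Q_0}f^pF^\eta\le2D$. Letting $N\to\infty$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-rh}]
By Jensen's inequality, $w_Q\le D\exp((\log w)_Q)\le D[(w^{1/2})_Q]^2$. Theorem
\ref{t-geh}, applied to $w^{1/2}$ with exponent $2$, gives the first assertion.
The weight $w^{1-p'}$ satisfies $[w^{1-p'}]_{p'}^{\rm cube}\le D^{p'-1}$. So,
after decreasing $\eta$, it obeys the same reverse H\"older inequality. The
other two assertions follow, with $\widetilde p:=1+(p-1)/(1+\eta)$.
\end{proof}

\subsection{Weights defined by cubes}

\begin{lemma}\label{l-cube}
If $[w]_p^{\rm cube}\le D$, then $(p,\frac1p\log w)$ is admissible for
$\nu=\uu*\uu*\uu$, with data depending only on $p$ and $D$.
\end{lemma}

\begin{proof}
Let $b:=\frac1p\log w$, $\alpha:=(1+\eta)p$, and $\beta:=(1+\eta)p'$, with
$\eta$ as in Corollary \ref{c-rh}. That corollary gives a constant $D_1$ such
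that, for any $r>0$,
$$(\uu_r*e^{\alpha b})^{1/\alpha}(\uu_r*e^{-\beta b})^{1/\beta}\le D_1.$$
By H\"older's inequality, this bound is inherited by averages of translates of
$b$, in particular by $\uu_r*b$ and $\uu_r*\uu_r*b$. As in \eqref{adm2}, it
implies $\uu_r*e^{\alpha b}\le D_1^\alpha e^{\alpha\,\uu_r*b}$. Applying this to
the three functions in turn, we obtain
$\nu_r*e^{\alpha b}\le D_1^{3\alpha}e^{\alpha\,\nu_r*b}$. Similarly,
$\nu_r*e^{-\beta b}\le D_1^{3\beta}e^{-\beta\,\nu_r*b}$. Hence \eqref{adm} holds
with the constant $D_1^6$.
\end{proof}

\subsection{Weights defined by balls}

Let $[w]_p^{\rm heat}:=\sup_{x,t}H_tw(x)\,[H_t(w^{1-p'})(x)]^{p-1}$.

\begin{lemma}\label{l-heat}
There exist $n_0$ and $C$, depending only on $p$ and $D$, such that
$[w]_p^{\rm ball}\le D$ and $n\ge n_0$ imply $[w]_p^{\rm heat}\le C$.
\end{lemma}

\begin{proof}
By translation and dilation, it suffices to bound
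$$\Theta(w):=\int w\,d\gamma\left(\int w^{1-p'}\,d\gamma\right)^{p-1}.$$
Define the radial weight $\overline w$ by letting $\log\overline w$ be the
average of $\log w$ over the orthogonal group. By H\"older's inequality,
$[\overline w]_p^{\rm ball}\le D$. For any ball $B$ centered at the origin,
Jensen's inequality gives
$$
w_B\le D\exp((\log w)_B)=D\exp((\log\overline w)_B)\le D\,\overline w_B.
$$
Likewise, $(w^{1-p'})_B\le D^{p'-1}(\overline w^{\,1-p'})_B$. By Lemma
\ref{l-ball}(ii), $\Theta(w)\le D^2\Theta(\overline w)$. So we may assume that
$w(x)=W(v(x))$, where $v(x):=\sqrt n\log(|x|^2/n)$.

We now use balls that are not centered at the origin. We claim that, for large
$n$ and any $v_0\in\R$, there exists a ball on which $v$ has a distribution with
density at least $c$ on $[v_0-1,v_0+1]$. By dilation, it suffices to treat
$v_0=\sqrt n\log(2/n)$, and we take the ball $B(e_1,1)$. A uniform point of this
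ball is $e_1+s\vartheta$, where $\vartheta$ is uniform on the unit sphere, $s$
is independent of $\vartheta$, and $\PP(s\ge1-1/n)\ge1/2$. The variable
$y:=\sqrt n\,\vartheta_1$ has density at least $c$ on $[-2,2]$. For
$s\in[1-1/n,1]$ and $|y|\le2$,
$$
v-v_0=\sqrt n\log\left(\frac{1+s^2}2+\frac{sy}{\sqrt n}\right)=y+O(n^{-1/2})
\quad\text{and}\quad\partial_yv=1+O(n^{-1/2}).
$$
The claim follows.

For $j\in\Z$, let $a_j:=\int_j^{j+1}W$ and $c_j:=\int_j^{j+1}W^{1-p'}$. The claim
and H\"older's inequality give, respectively,
$$
(a_j+a_{j+1})(c_j+c_{j+1})^{p-1}\le D_1:=C^pD
\quad\text{and}\quad a_jc_j^{p-1}\ge1.
$$
Hence $a_{j\pm1}\le D_1a_j$ and $c_{j\pm1}\le D_1^{p'-1}c_j$. By Lemma
\ref{l-ball}(i),
$$
\int w\,d\gamma\lesssim a_0\sum_{j\in\Z}D_1^{|j|}e^{-c\min\{j^2,\sqrt n|j|\}}
\le C_{p,D}\,a_0,
$$
provided that $n\ge n_0(p,D)$. Similarly,
$\int w^{1-p'}\,d\gamma\le C_{p,D}\,c_0$. Since $a_0c_0^{p-1}\le D_1$, this
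bounds $\Theta(w)$.
\end{proof}

The last ingredient is due to Slavin and Zatitskii. It is their transference
principle \cite[Corollary 3.4]{sz}, applied to the reverse H\"older inequality
on an interval.

\begin{lemma}[\cite{sz}]\label{l-sz}
Let $p\in(1,\infty)$ and $D\in[1,\infty)$. There exist $\eta>0$ and $C$,
depending only on $p$ and $D$, such that $[w]_p^{\rm heat}\le D$ implies
$H_t(w^{1+\eta})\le C(H_tw)^{1+\eta}$ on $\R^n$ for any $t>0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t-main}]
Let $b:=\frac1p\log w$, so that $\|f\|_{p,b}=\|f\|_{L^p(w)}$. If
$[w]_p^{\rm cube}\le D$, then $(p,b)$ is admissible by Lemma \ref{l-cube}.
Suppose instead that $[w]_p^{\rm ball}\le D$ and that $n$ is large. By Lemma
\ref{l-heat}, we may apply Lemma \ref{l-sz} to $w$ with exponent $p$ and to
$w^{1-p'}$ with exponent $p'$. This shows that $(p,b)$ is admissible for
$\nu=\gamma$. In both cases the data depend only on $p$ and $D$.

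Theorem \ref{t-gen} now gives \eqref{main} for any $n\ge n_0(p,D)$, with a
constant depending only on $p$ and $D$. The finitely many dimensions
$n<n_0(p,D)$ are covered by Theorem \ref{thA}. Theorem \ref{t-main} is proved.
\end{proof}

\end{document}
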